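\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\A}{\mathcal A}
\newcommand{\vt}{\vartheta}

\title{\bf Normalized ground states and nonlinear stability for the spherically symmetric Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the isotropic steady states
$$f_\ka=\phi(1-E/E_0),\qquad \ka>0,$$
of the asymptotically flat, spherically symmetric Einstein--Vlasov system. Here $\phi$ is increasing and vanishes at $0$ to an order $k\in(0,3/2)$, and $\ka$ measures the central redshift. For every $\ka$ below the first critical point of the ADM mass, we prove that $f_\ka$ is a strict local minimizer of the particle-number-Casimir functional with prescribed ADM mass. We then prove that $f_\ka$ is nonlinearly stable: nearby spherically symmetric data launch global solutions, and these stay close to $f_\ka$ for all time.

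\medskip\noindent
{\bf Key words:} Einstein--Vlasov system; Normalized ground states; Nonlinear stability; Global existence.

\smallskip\noindent
{\bf Mathematics Subject Classification:} 35Q83, 35Q76, 35B35, 35A15.
\end{abstract}

\section{Introduction}

For a metric $-e^{2\mu}dt^2+e^{2\la}dr^2+r^2d\Omega^2$, the spherically symmetric Einstein--Vlasov system reads
\begin{equation}\label{EV}
\begin{cases}
\pa_tf+e^{\mu-\la}\dfrac{v}{\vv}\cdot\nabla_xf-\big(w\,\pa_t\la+e^{\mu-\la}\vv\,\pa_r\mu\big)\dfrac xr\cdot\nabla_vf=0,\\[2mm]
e^{-2\la}=1-\dfrac{2m}{r},\qquad \pa_t\la=-4\pi re^{\mu+\la}j,\\[2mm]
\pa_r\mu=e^{2\la}\Big(\dfrac m{r^2}+4\pi rp\Big),\qquad \mu(t,\infty)=0.
\end{cases}
\end{equation}
Here $x,v\in\R^3$, $r=|x|$, $w=x\cdot v/r$, $\vv=\sqrt{1+|v|^2}$, and
$$\rho=\int\vv f\,dv,\quad j=\int wf\,dv,\quad p=\int\frac{w^2}{\vv}f\,dv,\quad m(t,r)=\int_{|x|<r}\rho\,dx.$$
The system describes a cluster of stars which interact only through their common gravitational field; see \cite{IT,Rein,ZP} for the physical background. By a \emph{state} we mean a measurable function $f\ge0$ which is invariant under simultaneous rotations of $x$ and $v$ and has finite norm
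$$\|f\|=\iint\vv|f|\,dv\,dx .$$
The quantities induced by a state are written $\rho_f,m_f,\la_f,\mu_f$. The flow conserves the ADM mass $M(f)=\|f\|$ and the Casimir functionals $\iint e^{\la_f}\chi(f)$.

Throughout the paper we fix a function
\begin{equation}\label{phi}
\phi(\eta)=\eta_+^k\varphi(\eta),\qquad 0<k<\tfrac32,\quad 0<\varphi\in C^1(\R),
\end{equation}
which is strictly increasing and unbounded on $[0,\infty)$. Examples are the polytropes $\eta_+^k$ and the King model $(e^\eta-1)_+$. For $y\in\R$ let
$$F_y(v)=\phi(1-e^{-y}\vv),\qquad g(y)=\int\vv F_y\,dv,\qquad h(y)=\frac13\int\frac{|v|^2}{\vv}F_y\,dv .$$
Steady states are obtained from the ansatz $f=\phi(1-E/E_0)$ with $E=e^\mu\vv$, that is, $f=F_{y(r)}(v)$ with $y=\log E_0-\mu$. It turns \eqref{EV} into
\begin{equation}\label{TOV}
m'=4\pi r^2g(y),\qquad y'=-\frac{m+4\pi r^3h(y)}{r(r-2m)},\qquad m(0)=0,\quad y(0)=\ka .
\end{equation}
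Each $\ka>0$ gives a compactly supported steady state $f_\ka$, with mass $M_\ka$. We put
$$\ka_*=\inf\Big\{\ka>0:\ \frac{dM_\ka}{d\ka}\le0\Big\}\in(0,\infty];$$
see Lemma \ref{mono}. This is the first turning point of the mass along the family.

\begin{definition}\label{def}
The steady state $f_\ka$ is called nonlinearly stable if for all $K,\varepsilon>0$ there is $\delta>0$ with the following property. Whenever a state $\mathring f\in C_c^1(\R^6)$ satisfies
\begin{equation}\label{data}
\mathring f\le K,\qquad \vv\le K\ \text{ on }\operatorname{supp}\mathring f,\qquad \|\mathring f-f_\ka\|<\delta,
\end{equation}
the solution of \eqref{EV} with $f(0)=\mathring f$ exists for all $t\ge0$, and
$$\sup_{t\ge0}\Big(\|f(t)-f_\ka\|+|\la(t)-\la_\ka|_\infty+|\mu(t)-\mu_\ka|_\infty\Big)<\varepsilon .$$
\end{definition}

The stability question goes back to Zel'dovich and Podurets \cite{ZP} and to Ipser and Thorne \cite{IT}. Its Newtonian counterpart is well understood; see Guo and Rein \cite{GR} and Lemou, M\'ehats and Rapha\"el \cite{LMR}. For \eqref{EV} the rigorous results concern the linearized system. Had\v zi\'c and Rein \cite{HR} proved linear stability at small redshift. Had\v zi\'c, Lin and Rein \cite{HLR} proved linear instability at large redshift, and showed that a cluster is linearly stable whenever the associated fluid star is. The linear stability of fluid stars is decided by the turning point principle of Had\v zi\'c and Lin \cite{HL}. Nonlinear stability is described as an open problem in the review \cite{Rein}, and we know of no nontrivial steady state for which it has been proved.

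There are two obstacles. The first is variational. Let $\chi(t)=t-\int_0^t\phi^{-1}$ and
\begin{equation}\label{I}
I(f)=M(f)-\iint e^{\la_f}\chi(f)\,dv\,dx .
\end{equation}
At fixed ADM mass this is, up to a constant, the particle-number-Casimir functional of Wolansky \cite{W}. Andr\'easson and Kunze \cite{AK1} found serious flaws in his construction of minimizers. In \cite{AK2} they solved the Euler--Lagrange equation by a fixed point argument, and left open whether steady states arise as minimizers. Note that $I$ is unbounded from below at fixed mass (Remark \ref{unb}). The second obstacle is global existence. It is known for small data \cite{RR} and for outgoing matter \cite{AKR}, but those proofs depend on dispersion, which is absent near a steady state.

For the first obstacle we use a Weierstrass field of extremals. In the compactness step we use a test function like that of Li and Zou \cite{LZ}, who built on Soave \cite{S}. They treat a Schr\"odinger system whose energy is also unbounded from below at prescribed masses, and they minimize inside a well. To a minimizer with missing mass they add that mass as a widely spread profile $s\star v$, $s\to-\infty$. The resulting function stays in the well, and the gain from the attraction decays more slowly in $s$ than the cost. This strict inequality makes minimizing sequences compact. In our setting the dilation is
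$$s\star\varrho(x)=e^{3s}\varrho(e^sx).$$
With $n=k+\frac32$, the gain is of order $e^s$ and the cost is of order $e^{3s/n}$. So the condition $n<3$ takes the place of the subquadratic coupling in \cite{LZ}.

Our first result answers the question of \cite{AK2}.

\begin{theorem}\label{thm1}
Let $0<\ka<\ka_*$ and $B>g(\ka)$. There is $\eta_0>0$ such that the set
$$\mathcal N=\{f\text{ a state}:\ \rho_f\le B,\ m_f\le m_\ka+\eta_0\}$$
has the following properties.
\begin{itemize}
\item[(1)] $f_\ka$ is the unique minimizer of $I$ on $\{f\in\mathcal N: M(f)=M_\ka\}$.
\item[(2)] If $f_i\in\mathcal N$, $M(f_i)\to M_\ka$ and $I(f_i)\to I(f_\ka)$, then $\|f_i-f_\ka\|\to0$.
\end{itemize}
Moreover, if $\ka$ is small, depending on $B$, then $f_\ka$ is the unique minimizer of $I$ among all states with $\rho_f\le B$ and $M(f)=M_\ka$.
\end{theorem}

The main result is the following.

\begin{theorem}\label{thm2}
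For every $0<\ka<\ka_*$ the steady state $f_\ka$ is nonlinearly stable. For small $\delta$, the solutions with data \eqref{data} have uniformly bounded momentum support, and their spacetimes are future timelike geodesically complete.
\end{theorem}

\begin{remark}
Theorem \ref{thm2} makes no a priori assumption on the perturbed solution, and it is not restricted to the nearly Newtonian regime. It concerns spherically symmetric perturbations only. We do not claim asymptotic stability, nor that stability is lost at $\ka_*$.
\end{remark}

\begin{remark}
Several other ingredients have classical sources. The passage from $f$ to $\rho$ follows \cite{W}. The well is described by a Weierstrass field of extremals. Stability is deduced from compactness as in \cite{CL,GR}. Integrating the pointwise matter terms along characteristics by parts is an idea of Rein, Rendall and Schaeffer \cite{RRS}, who used it on finite time intervals away from the centre. We make it uniform in time, and valid up to the centre, by a Morawetz type estimate for fast particles. That estimate holds because $f_\ka$ has no photon sphere (Lemma \ref{trap}).
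\end{remark}

Section 2 contains preliminary facts. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 3 and 4. Two lemmas on the system \eqref{TOV} are proved in the appendices. We write $|\cdot|_\infty$ for the supremum norm and $C,c$ for positive constants that may vary.

\section{Preliminaries}

We begin with the functions $g$ and $h$. Recall that $n=k+\frac32\in(\frac32,3)$.

\begin{lemma}\label{eos}
\begin{itemize}
\item[(1)] $g(y)=y_+^n\tilde g(y)$ and $h(y)=y_+^{n+1}\tilde h(y)$, where $\tilde g,\tilde h\in C^1(\R)$ are positive on $[0,\infty)$. Moreover $3h\le g$, $h'=g+h$ and $g'\ge4g$.
\item[(2)] If $y\in\R$ and $u=u(v)\ge0$ satisfies $\int\vv u\,dv<\infty$, then
\begin{equation}\label{leg}
\int\chi(u)\,dv\le e^{-y}\Big(\int\vv u\,dv+h(y)\Big),
\end{equation}
with equality if and only if $u=F_y$ a.e.
\end{itemize}
\end{lemma}

\begin{proof}
Both functions vanish for $y\le0$. For $y>0$,
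$$g(y)=4\pi\int_1^{e^y}\phi(1-e^{-y}\epsilon)\,\epsilon^2\sqrt{\epsilon^2-1}\,d\epsilon,\qquad
h(y)=\frac{4\pi}3\int_1^{e^y}\phi(1-e^{-y}\epsilon)(\epsilon^2-1)^{3/2}d\epsilon .$$
Substituting $\epsilon=1+\theta(e^y-1)$, so that $1-e^{-y}\epsilon=(1-\theta)(1-e^{-y})$, gives the two factorizations. Substituting $\epsilon=e^y\theta$ gives
$$e^{-4y}g(y)=4\pi\int_{e^{-y}}^1\phi(1-\theta)\,\theta^2\sqrt{\theta^2-e^{-2y}}\,d\theta .$$
The right side increases with $y$, so $g'\ge4g$. The bound $3h\le g$ is clear.

The strictly concave function $t\mapsto\chi(t)-e^{-y}\vv t$ on $[0,\infty)$ has its maximum at $t=F_y(v)$ only. The maximal value is $\Phi(1-e^{-y}\vv)$, where $\Phi(\eta)=\int_0^\eta\phi$. An integration by parts gives $\int\Phi(1-e^{-y}\vv)\,dv=e^{-y}h(y)$, which proves (2). Differentiating this identity in $y$ gives $h'=g+h$.
\end{proof}

Thus $g$ is a bijection of $[0,\infty)$. For $\varrho\ge0$ put
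$$\Theta(\varrho)=\int\chi\big(F_{g^{-1}(\varrho)}\big)\,dv=\min_{y\in\R}e^{-y}\big(\varrho+h(y)\big).$$
This function is continuous and concave. Taking $y=0$ for the upper bound, and using $e^{-y}\ge1-y$ at $y=g^{-1}(\varrho)$ for the lower bound, we get
\begin{equation}\label{Theta}
\varrho-C_B\,\varrho^{1+1/n}\le\Theta(\varrho)\le\varrho\qquad\text{for }0\le\varrho\le B .
\end{equation}
For a radial density $\varrho(x)$ let $f^\varrho(x,v)=F_{g^{-1}(\varrho(x))}(v)$. Its energy density is $\varrho$, and by \eqref{leg},
\begin{equation}\label{red}
I(f)\ge I(f^{\rho_f})=\int\big(\rho_f-e^{\la_f}\Theta(\rho_f)\big)\,dx .
\end{equation}

\begin{remark}\label{unb}
Let $\varrho=(1-\epsilon)/(8\pi r^2)$ for $r<2M/(1-\epsilon)$, and $\varrho=0$ otherwise. The mass is $M$, and $e^{\la}=\epsilon^{-1/2}$ on the support. Hence $I(f^\varrho)\to-\infty$ as $\epsilon\to0$.
\end{remark}

We use two known results.

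\begin{lemma}[\cite{RaR}]\label{static}
For every $\ka>0$, problem \eqref{TOV} has a unique solution $(m_\ka,y_\ka)$ on $[0,\infty)$. It satisfies $2m_\ka<r$ for $r>0$, and $y_\ka$ has a zero $R_\ka$. The function $f_\ka=F_{y_\ka(r)}(v)$ is a steady state of \eqref{EV}, with $\mu_\ka=y_\ka(\infty)-y_\ka$.
\end{lemma}

\begin{lemma}[\cite{RR}]\label{local}
A state $\mathring f\in C^1_c(\R^6)$ with $2m_{\mathring f}<r$ for $r>0$ launches a unique classical solution of \eqref{EV} on a maximal interval $[0,T)$. If $|v|$ is bounded on $\bigcup_{t<T}\operatorname{supp}f(t)$, then $T=\infty$.
\end{lemma}

Such a solution is constant along characteristics, the characteristic flow preserves the measure $e^{\la}dv\,dx$, and $\pa_tm=-4\pi r^2e^{\mu-\la}j$. Therefore $|f(t)|_\infty$, $M(f(t))$ and $I(f(t))$ do not depend on $t$.

The next two lemmas are proved in Appendices A and B.

\begin{lemma}\label{mono}
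For each $R>0$, the map $\ka\mapsto(y_\ka,m_\ka/r^3)\in C([0,R])^2$ is of class $C^1$. The radius $R_\ka$ is continuous, $M_\ka$ is of class $C^1$, $M_\ka\to0$ as $\ka\to0$, and $\ka_*>0$. Moreover
$$\pa_\ka m_\ka(r)>0\qquad\text{for all } r>0,\ 0<\ka<\ka_* .$$
\end{lemma}

\begin{lemma}\label{trap}
For every $\ka>0$ we have $\sup_{r>0}r\mu_\ka'(r)<1$. In particular $3m_\ka(r)<r$ for $r>0$.
\end{lemma}

Finally we compare the metrics of nearby states.

\begin{lemma}\label{metric}
Let $\ka>0$ and $B\ge g(\ka)$. Let $f$ be a state with $\rho_f\le B$ and $\|f-f_\ka\|\le\eta$, and put $d(r)=\int\vv|f-f_\ka|\,dv$. If $\eta$ is small, depending on $\ka$ and $B$, then $\sup 2m_f/r<1$ and
$$\frac{|m_f-m_\ka|(r)}{r^2}+\int_r^\infty d(s)\,ds\le\frac{C_B\,\eta^{1/3}}{(1+r)^2},\qquad
|\la_f-\la_\ka|_\infty+|\mu_f-\mu_\ka|_\infty+\int_0^\infty s\,d(s)\,ds\le C_B\,\eta^{1/3}.$$
\end{lemma}

\begin{proof}
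We have $d\le2B$ and $4\pi\int_0^\infty s^2d(s)\,ds\le\eta$. Hence $|m_f-m_\ka|\le\min\{9Br^3,\eta\}$ and $\int_r^\infty d\le\eta/r^2$. Splitting the integral at $\eta^{1/3}$ gives $\int_0^\infty d\le(2B+1)\eta^{1/3}$. This proves the first estimate, and with it the assertions on $2m_f/r$ and $\la_f$. Integrating the first estimate in $r$ bounds $\int_0^\infty s\,d(s)\,ds$. The bound for $\mu_f$ then follows from $\mu=-\int_r^\infty e^{2\la}(m/s^2+4\pi sp)\,ds$ and $|p_f-p_\ka|\le d$.
\end{proof}

\section{The constrained minimization problem}

In this section we fix $\ka_1\in(0,\ka_*)$ and $B\ge g(\ka_1)$. Choose $\ka_2>\ka_1$ with $g(\ka_2)>B$. At $r=0$ we have $m_\ka/r^3=\frac{4\pi}3g(\ka)$, and $g'(\ka)>0$. So by Lemma \ref{mono} there is $r_0>0$ such that
$$m_{\ka_2}(r)>\tfrac{4\pi}3Br^3\quad\text{and}\quad\pa_\ka m_\ka(r)>0\qquad\text{for }0<r\le r_0,\ 0<\ka\le\ka_2 .$$
We define the well and the minimal levels by
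$$\A=\{f\text{ a state}:\ \rho_f\le B,\ m_f(r)\le m_{\ka_1}(r)\text{ for }r\ge r_0\},$$
$$e(M)=\inf\{I(f):\ f\in\A,\ M(f)=M\},\qquad 0\le M\le M_{\ka_1}.$$
By Lemma \ref{trap}, every $f\in\A$ satisfies $3m_f\le r$, so $e^{\la_f}\le\sqrt3$. Also $f_\ka\in\A$ for $\ka\le\ka_1$, and $e(0)=0$.

We first describe the geometry of the well.

\begin{lemma}\label{field}
If $0<\ka\le\ka_1$, then $e(M_\ka)=I(f_\ka)$, and $f_\ka$ is the only minimizer.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the open set of all $(r,a)\in(0,\infty)^2$ such that $a<\ka_*$, or $r<r_0$ and $a<\ka_2$. For fixed $r$ the admissible $a$ form an interval, on which $\pa_am_a(r)>0$. Hence $(r,a)\mapsto(r,m_a(r))$ is a $C^1$ diffeomorphism of $\mathcal U$ onto an open set $\mathcal V$. Put
$$\zeta_a=e^{\la_a-y_a},\qquad N_a(r)=4\pi\int_0^rs^2\zeta_a\,(g+h)(y_a)\,ds .$$
By the equality case of \eqref{leg}, $N_a(\infty)=\iint e^{\la_a}\chi(f_a)$.

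From \eqref{TOV} we get $\zeta_a'=4\pi re^{2\la_a}(g+h)(y_a)\zeta_a$. We differentiate $N_a'=\zeta_am_a'+4\pi r^2\zeta_ah(y_a)$ with respect to $a$. Using $h'=g+h$ and $\pa_a\la_a=e^{2\la_a}\pa_am_a/r$, we find
$$\pa_aN_a'=\zeta_a\,\pa_am_a'+4\pi r^2\zeta_a(g+h)(y_a)\,\pa_a\la_a=(\zeta_a\,\pa_am_a)' .$$
Thus $\pa_aN_a=\zeta_a\,\pa_am_a$. The function $W\in C^1(\mathcal V)$ defined by $W(r,m_a(r))=N_a(r)$ is therefore nonnegative and satisfies
$$\pa_mW=\zeta_a,\qquad\pa_rW=4\pi r^2\zeta_a\,h(y_a).$$

Now let $f\in\A$ with $M(f)=M_\ka$, and let $r_1=\max\{r\ge0:m_f(r)=0\}$. Since $m_a(r)\le M_a\to0$ as $a\to0$, the definition of $\A$ shows that $(r,m_f(r))\in\mathcal V$ for all $r>r_1$. Write $m_f(r)=m_{a(r)}(r)$. The function $a(r)$ is locally Lipschitz, and $\la_f(r)=\la_{a(r)}(r)$. Inequality \eqref{leg} with $y=y_{a(r)}(r)$ gives
\begin{equation}\label{cal}
4\pi r^2e^{\la_f}\int\chi(f)\,dv\le\pa_mW\,m_f'+\pa_rW=\frac d{dr}W(r,m_f(r))\qquad\text{for a.e. }r>r_1 .
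\end{equation}
The radius $R_a$ is bounded for $a$ near $\ka$, and $M_a$ is strictly increasing there. So for large $r$ the value $a(r)$ is determined by $M_{a(r)}=m_f(r)$. Consequently $a(r)\to\ka$ and $W(r,m_f(r))\to N_\ka(\infty)$ as $r\to\infty$. Integrating \eqref{cal} and using $W\ge0$, we obtain $I(f)\ge I(f_\ka)$.

If equality holds, then $f(x,\cdot)=F_{y_{a(r)}(r)}$ for a.e. $r>r_1$. Differentiating $m_f(r)=m_{a(r)}(r)$ then gives $a'(r)\,\pa_am_a(r)=0$. Hence $a\equiv\ka$, $r_1=0$ and $f=f_\ka$.
\end{proof}

The next lemma is the counterpart of the strict inequality of \cite{LZ}.

\begin{lemma}\label{strict}
If $0\le M'<M\le M_{\ka_1}$, then $e(M)<e(M')$.
\end{lemma}

\begin{proof}
Let $f'$ be the compactly supported minimizer for $e(M')$, with $f'=0$ if $M'=0$. Let $\varrho$ be the multiple of the indicator function of $\{1<|x|<2\}$ with integral $M-M'$. We test with
$$f^{(s)}=f'+f^{\,s\star\varrho}.$$
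For $s\ll-1$ we have $s\star\varrho\le B$, and $s\star\varrho$ is supported in $\{r>R_{\ka_1}\}$ and outside the support of $f'$. Hence $f^{(s)}\in\A$ and $M(f^{(s)})=M$. The function $\la$ is unchanged on the support of $f'$. By \eqref{Theta} and $1+m/r\le e^\la\le\sqrt3$,
\begin{align*}
I(f^{(s)})-e(M')&=\int\big(s\star\varrho-e^{\la}\Theta(s\star\varrho)\big)\,dx\\
&\le C\int(s\star\varrho)^{1+1/n}dx-\int\frac{m}{r}\,(s\star\varrho)\,dx\le Ce^{3s/n}-ce^{s}.
\end{align*}
In the last step we kept only the contribution of $s\star\varrho$ to $m$. Since $n<3$, the right side is negative for $s\ll-1$.
\end{proof}

We can now prove compactness.

\begin{lemma}\label{cpt}
Let $0<\ka\le\ka_1$ and $f_i\in\A$. If $M(f_i)\to M_\ka$ and $I(f_i)\to I(f_\ka)$, then $\|f_i-f_\ka\|\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Write $\rho_i,m_i,\la_i$ for the quantities induced by $f_i$. We may assume that $\rho_i\to\varrho$ weakly$^*$ in $L^\infty$. Then $f^\varrho\in\A$ and $M':=\int\varrho\le M_\ka$. The $m_i$ converge locally uniformly, and $m_i/r\le C\min\{r^2,1/r\}$. So $\la_i\to\la:=\la_{f^\varrho}$ uniformly.

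By \eqref{Theta},
$$\int_{|x|>R}\big(\rho_i-e^{\la_i}\Theta(\rho_i)\big)\ge-\int_{|x|>R}(e^{\la_i}-1)\rho_i\ge-\frac CR .$$
On $\{|x|<R\}$ we use the concavity of $\Theta$ to pass to the weak limit. Letting $R\to\infty$ and using \eqref{red}, we get
$$e(M_\ka)=\lim_{i\to\infty}I(f_i)\ge I(f^\varrho)\ge e(M').$$
Lemma \ref{strict} forces $M'=M_\ka$, and then Lemma \ref{field} gives $f^\varrho=f_\ka$. Since no mass is lost, $\int\psi\,(\rho_i-\rho_\ka)\to0$ for every bounded continuous $\psi$.

Consider
$$D_i=\big[\chi(f_\ka)-e^{-y_\ka}\vv f_\ka\big]-\big[\chi(f_i)-e^{-y_\ka}\vv f_i\big]\ge0 .$$
The function $y_\ka$ is bounded and $\la_i\to\la_\ka$ uniformly, so
$$\iint e^{\la_i}D_i=\iint e^{\la_i}\chi(f_\ka)-M(f_i)+I(f_i)+\int e^{\la_i-y_\ka}(\rho_i-\rho_\ka)\to0 .$$
Along a subsequence $D_i\to0$ a.e. At each point, $D_i$ is a convex function of the value $f_i$ which vanishes only at $f_\ka$. Hence $f_i\to f_\ka$ a.e. Together with $\|f_i\|\to\|f_\ka\|$, this gives $\|f_i-f_\ka\|\to0$.
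\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $\ka_1\in(\ka,\ka_*)$ with $g(\ka_1)\le B$. The function $m_{\ka_1}-m_\ka$ is positive for $r>0$ and constant for large $r$. So $\eta_0=\inf_{r\ge r_0}(m_{\ka_1}-m_\ka)$ is positive, and $\mathcal N\subset\A$. Now (1) and (2) follow from Lemmas \ref{field} and \ref{cpt}.

For the last assertion, fix $\ka_1<\ka_*$ with $g(\ka_1)\le B$. If $\ka$ is small, then $M_\ka\le m_{\ka_1}(r_0)$. Every state with $\rho_f\le B$ and $M(f)=M_\ka$ then lies in $\A$, and Lemma \ref{field} applies.
\end{proof}

\section{The time-dependent problem}

In this section we fix $\ka>0$. The constants $C,c,C_0,C_1,A_0$ depend only on $f_\ka$. We show that the momenta stay bounded as long as a solution stays close to $f_\ka$. The difficulty is that the force on a particle contains the pointwise values of $p$ and $j$, which $\|f-f_\ka\|$ does not control.

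Let $f$ be a solution as in Lemma \ref{local}. Along a characteristic, $L=|x\times v|^2$ is constant. We assume $L>0$, so that $r>0$. We use the parameter $\tau$ given by $d\tau=e^{\mu-\la}dt$, and a dot denotes $d/d\tau$. With $\beta=w/\vv$, the characteristic equations of \eqref{EV} are
\begin{equation}\label{char}
\dot r=\beta,\qquad \dot w=\frac L{r^3\vv}-\vv e^{2\la}\Big(\frac m{r^2}+4\pi r(p-\beta j)\Big).
\end{equation}
Define $\ell$, the rapidity $\vt$, and $P$ by
$$\ell=\sqrt{1+L/r^2},\qquad w=\ell\sinh\vt,\qquad\vv=\ell\cosh\vt,\qquad P=\frac{L}{r^3\ell^2}=\frac{1-\ell^{-2}}r .$$
Then $\beta=\tanh\vt$ and $\dot\ell=-P\beta\ell$.

\begin{lemma}\label{boost}
Let $B\ge g(\ka)$ and $\omega>0$. There is $\eta>0$ such that the following holds. If $\rho\le B$ and $\|f(t)-f_\ka\|\le\eta$ on $[0,T']$, then there are functions $J(t,r)$ and $G(t,r)$ with
\begin{equation}\label{small}
|J|\le\omega,\qquad|G-\mu_\ka'|\le\frac{\omega}{(1+r)^2},
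\end{equation}
such that $\tilde\vt=\vt+J(t,r)$ satisfies
\begin{equation}\label{theta}
\dot{\tilde\vt}=P-G
\end{equation}
on $[0,T']$, along every characteristic with $L>0$.
\end{lemma}

\begin{proof}
We have $\dot w=-P\beta w+\vv\dot\vt$ and $L/(r^3\vv)+P\beta w=P\vv$. So \eqref{char} gives
\begin{equation}\label{theta0}
\dot\vt=P-e^{2\la}\frac m{r^2}-4\pi re^{2\la}(p-\beta j).
\end{equation}

We remove the last term with the balance law for radial momentum. Along characteristics,
$$\frac d{dt}\Big(\frac{e^\la w}r\Big)=\frac{e^\mu}{r}\Big(\frac{w^2}{\vv}\pa_r\la-\vv\,\pa_r\mu+\frac L{r^3\vv}-\frac{w^2}{r\vv}\Big).$$
The Vlasov equation is the continuity equation for the density $e^\la f$. We multiply it by $e^\la w/r$, integrate in $v$, and multiply by $r^2$. Since $\pa_r\la=e^{2\la}(4\pi r\rho-m/r^2)$, we have $p\,\pa_r\la-\rho\,\pa_r\mu=-e^{2\la}m(\rho+p)/r^2$. The result is
\begin{equation}\label{bal}
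\pa_t\big(re^{2\la}j\big)+\pa_r\big(re^{\mu+\la}p\big)=\Gamma:=e^{\mu+\la}\Big(p_\perp-p-e^{2\la}\frac mr(\rho+p)\Big),
\end{equation}
where $p_\perp=\int L\,r^{-2}\vv^{-1}f\,dv$. Put
$$J=4\pi\int_r^\infty se^{2\la}j\,ds,\qquad\Sigma=4\pi\int_r^\infty\Gamma\,ds,\qquad G=e^{2\la}\frac m{r^2}-e^{\la-\mu}\Sigma .$$
By \eqref{bal}, $\pa_tJ=4\pi re^{\mu+\la}p+\Sigma$. Hence
$$\dot J=e^{\la-\mu}\pa_tJ+\beta\,\pa_rJ=4\pi re^{2\la}(p-\beta j)+e^{\la-\mu}\Sigma .$$
Adding this to \eqref{theta0} gives \eqref{theta}.

For the steady state we have $j=0$, $p_\perp=2p$ and $p'=-(\rho+p)\mu'$, from which \eqref{bal} follows directly. Thus $\Sigma_\ka=-4\pi re^{\mu_\ka+\la_\ka}p_\ka$ and $G_\ka=\mu_\ka'$. Each of $|j|$, $|\rho-\rho_\ka|$, $|p-p_\ka|$ and $|p_\perp-p_{\perp,\ka}|$ is at most the function $d$ of Lemma \ref{metric}. Also $\rho_\ka$ is bounded with compact support, and $m_\ka/r^2\le C(1+r)^{-2}$. So Lemma \ref{metric} gives
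$$|J|\le C_B\eta^{1/3},\qquad|\Sigma-\Sigma_\ka|+|G-G_\ka|\le C_B\eta^{1/3}(1+r)^{-2},$$
and \eqref{small} holds for small $\eta$.
\end{proof}

In the next lemma it is essential that $C_1$ does not depend on $B$ or $T'$.

\begin{lemma}\label{mom}
There is $C_1\ge1$, and for every $B\ge g(\ka)$ there is $\eta_1>0$, with the following property. If $\rho\le B$ and $\|f(t)-f_\ka\|\le\eta_1$ on $[0,T']$, then every characteristic satisfies
$$\langle v(t)\rangle\le C_1\langle v(0)\rangle^2\qquad\text{for }0\le t\le T'.$$
\end{lemma}

\begin{proof}
By continuity of the flow we may assume $L>0$. We apply Lemma \ref{boost} with a small $\omega\le1$ that depends only on $f_\ka$.

\emph{Step 1: fast particles escape.} By Lemma \ref{trap} and the form of $\mu_\ka'$ for $r>R_\ka$, there are $c,C_0>0$ with
$$r\mu_\ka'\le1-2c,\qquad0\le\mu_\ka'\le C_0(1+r)^{-2}.$$
From \eqref{small} and \eqref{theta},
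$$(1+r)^2\frac d{d\tau}\Big(\frac{r\tilde\vt}{1+r}\Big)\ge Q-2\omega,\qquad Q:=\vt\tanh\vt+(1+r)\big(1-\ell^{-2}-r\mu_\ka'\big).$$
If $\ell^{-2}\le c$, then $Q\ge c$. If $\ell^{-2}>c$, then $\cosh\vt\ge\sqrt c\,\vv$ and $Q\ge\vt\tanh\vt-C_0$. Hence there is $A_0\ge1$ such that $Q\ge c$ whenever $\vv\ge A_0$. For $\omega\le c/4$ we conclude that
\begin{equation}\label{mor}
\frac d{d\tau}\Big(\frac{r\tilde\vt}{1+r}\Big)\ge\frac{c}{2(1+r)^2}\qquad\text{whenever }\vv\ge A_0 .
\end{equation}

Let $V$ be the maximum of $\langle v(t)\rangle$ on $[0,T']$, attained at $t_1$. We may assume $V>A_0$. Let $t_0\ge0$ be the smallest time such that $\vv\ge A_0$ on $[t_0,t_1]$. Then $\langle v(t_0)\rangle\le A_0\langle v(0)\rangle$, and $|\tilde\vt|\le\log(2V)+1$ on this interval. Integrating \eqref{mor} bounds the integral of $(1+r)^{-2}$. Integrating \eqref{theta}, with $|G|\le C(1+r)^{-2}$, then bounds the integral of $P\ge0$. We obtain
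\begin{equation}\label{int}
\int_{t=t_0}^{t=t_1}\Big(\frac1{(1+r)^2}+P\Big)\,d\tau\le C(1+\log V).
\end{equation}

\emph{Step 2: the particle energy is almost conserved.} Let
$$\mathcal E=\mu_\ka(r)+\log\ell+\log\cosh\tilde\vt .$$
Then $|\mathcal E-\mu_\ka(r)-\log\vv|\le\omega$. By \eqref{theta},
$$\dot{\mathcal E}=(\tanh\tilde\vt-\tanh\vt)(P-\mu_\ka')+(\mu_\ka'-G)\tanh\tilde\vt .$$
So \eqref{small} gives $|\dot{\mathcal E}|\le C\omega\big(P+(1+r)^{-2}\big)$, and by \eqref{int},
$$\log V\le\log\langle v(t_0)\rangle+|\mu_\ka|_\infty+C\omega(1+\log V).$$
Here we used $\mu_\ka\le0$. We fix $\omega$ with $C\omega\le\frac12$. Then $V\le e^{2|\mu_\ka|_\infty+1}A_0^2\langle v(0)\rangle^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $0<\ka<\ka_*$, $K\ge1$ and $\varepsilon>0$. Put
$$A=C_1K^2,\qquad B=g(\ka)+K\int_{\vv\le2A}\vv\,dv .$$
For this $B$, take $\eta_0$ from Theorem \ref{thm1} and $\eta_1$ from Lemma \ref{mom}. Fix $\eta\le\min\{\eta_0,\eta_1\}$ so small that Lemma \ref{metric} applies and $\eta+C_B\eta^{1/3}<\varepsilon$. By Theorem \ref{thm1}(2) there is $\gamma>0$ such that
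\begin{equation}\label{imp}
f\in\mathcal N,\quad|M(f)-M_\ka|+|I(f)-I(f_\ka)|\le\gamma\quad\Longrightarrow\quad\|f-f_\ka\|\le\eta/2 .
\end{equation}
The function $\chi$ is Lipschitz on bounded sets. So by Lemma \ref{metric} there is $\delta\in(0,\eta/2)$ such that all data \eqref{data} satisfy $2m_{\mathring f}<r$ and $|M(\mathring f)-M_\ka|+|I(\mathring f)-I(f_\ka)|\le\gamma$.

Let $f$ be the solution with such data, on its maximal interval $[0,T)$. The quantities
$$V(t)=\max_{\operatorname{supp}f(t)}\vv\qquad\text{and}\qquad\|f(t)-f_\ka\|$$
are continuous in $t$. At $t=0$ they are at most $A$ and $\eta/2$. Suppose that they are at most $2A$ and $\eta$ on an interval $[0,T']\subset[0,T)$. Since $f\le K$, we have $\rho\le B$ there, and Lemma \ref{mom} gives $V(t)\le A$. Moreover $|m-m_\ka|\le\eta_0$, so $f(t)\in\mathcal N$. As $M$ and $I$ are conserved, \eqref{imp} gives $\|f(t)-f_\ka\|\le\eta/2$.

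By continuity, the improved bounds hold on all of $[0,T)$. Lemma \ref{local} gives $T=\infty$, and Lemma \ref{metric} gives the estimate in Definition \ref{def}.

Finally, every future directed timelike geodesic is a characteristic, and its proper time is $\int e^{\mu}\vv^{-1}dt$. The function $\mu$ is bounded, and $\vv$ is bounded along the geodesic by Lemma \ref{mom}. So the proper time is infinite.
\end{proof}

\appendix
\section{Proof of Lemma \ref{mono}}

With $u=m/r^3$, problem \eqref{TOV} becomes
$$u(r)=4\pi\int_0^1\theta^2g(y(\theta r))\,d\theta,\qquad y(r)=\ka-\int_0^rs\,\frac{u+4\pi h(y)}{1-2s^2u}\,ds .$$
This is a Volterra equation for $y\in C([0,R])$ with a $C^1$ nonlinearity. Its linearization is invertible by Gronwall's inequality, so the implicit function theorem gives the $C^1$ dependence on $\ka$. Since $y_\ka'<0$ for $r>0$, the zero $R_\ka$ is continuous in $\ka$. Hence $M_\ka$ is of class $C^1$. Because $g'=0$ on $(-\infty,0]$,
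\begin{equation}\label{out}
\pa_\ka m_\ka(r)=\frac{dM_\ka}{d\ka}\qquad\text{for }r\ge R_\ka .
\end{equation}

\emph{Small $\ka$.} Put $s=\ka^{(n-1)/2}r$, $y=\ka z(s)$ and $u=\ka^nU(s)$. Then
$$U(s)=4\pi\int_0^1\theta^2\big[z_+^n\tilde g(\ka z)\big](\theta s)\,d\theta,\qquad
z(s)=1-\int_0^s\sigma\,\frac{U+4\pi\ka z_+^{n+1}\tilde h(\ka z)}{1-2\ka\sigma^2U}\,d\sigma .$$
These equations are of class $C^1$ in $\ka$ up to and including $\ka=0$. At $\ka=0$ they reduce to the Lane--Emden equation of index $n<5$, whose solution is negative at some $s_0$. By the implicit function theorem, for small $\ka$ we have $z(s_0)<0$, and $U\ge c$ and $|\pa_\ka U|\le C$ on $[0,s_0]$. Since $m_\ka(r)=\ka^{(3-n)/2}s^3U$, it follows that $M_\ka\to0$, and
$$\ka^{(n-1)/2}\,\pa_\ka m_\ka(r)=\frac{3-n}2\,s^3U+\frac{n-1}2\,s\,\pa_s(s^3U)+\ka s^3\pa_\ka U .$$
The middle term is nonnegative, so the right side is positive for $0<s\le s_0$ and small $\ka$. With \eqref{out}, this shows that $\ka_*>0$ and that $\pa_\ka m_\ka>0$ on $(0,\infty)$ for small $\ka$.

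\emph{Continuation.} The function $r^{-3}\pa_\ka m_\ka(r)$ is continuous in $(r,\ka)$. For $\ka<\ka_*$ it is positive at $r=0$ and, by \eqref{out}, for $r\ge R_\ka$. Suppose that it has a zero for some $\ka<\ka_*$, and take the smallest such $\ka$. Then $\pa_\ka m_\ka\ge0$, and it vanishes at some $\bar r\in(0,R_\ka)$. Its $r$-derivative $4\pi r^2g'(y_\ka)\pa_\ka y_\ka$ vanishes there too, so $\pa_\ka y_\ka(\bar r)=0$. The pair $(\pa_\ka m_\ka,\pa_\ka y_\ka)$ solves a homogeneous linear system on $(0,\infty)$, so it vanishes identically. This contradicts $\pa_\ka y_\ka(0)=1$. \qed

\section{A non-trapping result}

We prove Lemma \ref{trap}, in scale invariant variables similar to those of Bondi \cite{B}. We drop the index $\ka$ and put
$$D=r\frac d{dr},\qquad b=1-\frac{2m}r,\qquad X=4\pi r^2(\rho+p),\qquad Y=4\pi r^2p,\qquad q=r\mu'=\frac{m/r+Y}b .$$
Then $b(1+2q)=1+2Y$. From \eqref{TOV} and $h'=g+h$ we get $D(m/r)=X-qb$ and $DY=2Y-qX$. Also $Dy=-q$, and $(g+h)'\ge4(g+h)$ by Lemma \ref{eos}. Therefore
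\begin{equation}\label{Dq}
Dq=\frac{(1+q)X-1}b+(1-q)(1+2q),\qquad DX\le(2-4q)X .
\end{equation}
Since $\rho$ is nonincreasing, $4\pi r^2\rho\le3m/r$. This means that
\begin{equation}\label{X}
X\le\frac{3m}r+Y=1-(1-q)b .
\end{equation}

The function $q$ tends to $0$ as $r\to0$ and as $r\to\infty$, so it suffices to show that it never equals $1$. Suppose that $r_2$ is the first radius with $q=1$, and let $r_1$ be the last radius below $r_2$ with $q=\frac12$. Consider
$$Z=X-\tfrac12-q(1-q).$$
At $r_1$ we have $b=\frac12+Y$, so \eqref{X} gives $X\le\frac34-\frac Y2$. If $Y=0$, then $X=0$. In either case $Z(r_1)<0$.

Assume that $Z$ has a first zero in $(r_1,r_2]$. There $\frac12<q\le1$ and $1/b\le1+2q\le3$, and
$$(1+q)X-1=(1-q)\big(q^2+q-\tfrac12\big)\ge0 .$$
By \eqref{Dq},
$$Dq-2X=\frac{(1+q)X-1}b-q\le-3q^3+\frac72q-\frac32<0 .$$
The last inequality holds because $3q^3+\frac34+\frac34\ge3(\frac{27}{16})^{1/3}q>\frac72q$. Hence $DZ\le(2q-1)(Dq-2X)<0$, which is impossible at a first zero.

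Thus $Z(r_2)<0$, that is, $X(r_2)<\frac12$. Then \eqref{Dq} gives $Dq(r_2)=(2X-1)/b<0$, which contradicts the choice of $r_2$. So $\sup q<1$, and \eqref{X} gives $3m<r$. \qed

\begin{thebibliography}{99}
\bibitem{AK1} H. Andr\'easson, M. Kunze, Comments on the paper `Static solutions of the Vlasov--Einstein system' by G. Wolansky, Arch. Ration. Mech. Anal. 235 (2020).
\bibitem{AK2} H. Andr\'easson, M. Kunze, Static solutions to the spherically symmetric Einstein--Vlasov system: a particle-number-Casimir approach, SIAM J. Math. Anal. 55 (2023).
\bibitem{AKR} H. Andr\'easson, M. Kunze, G. Rein, Global existence for the spherically symmetric Einstein--Vlasov system with outgoing matter, Comm. Partial Differential Equations 33 (2008).
\bibitem{B} H. Bondi, Massive spheres in general relativity, Proc. Roy. Soc. London Ser. A 282 (1964).
\bibitem{CL} T. Cazenave, P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982).
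\bibitem{GR} Y. Guo, G. Rein, Stable steady states in stellar dynamics, Arch. Ration. Mech. Anal. 147 (1999).
\bibitem{HL} M. Had\v zi\'c, Z. Lin, Turning point principle for relativistic stars, Comm. Math. Phys. 387 (2021).
\bibitem{HLR} M. Had\v zi\'c, Z. Lin, G. Rein, Stability and instability of self-gravitating relativistic matter distributions, Arch. Ration. Mech. Anal. 241 (2021).
\bibitem{HR} M. Had\v zi\'c, G. Rein, Stability for the spherically symmetric Einstein--Vlasov system: a coercivity estimate, Math. Proc. Cambridge Philos. Soc. 155 (2013).
\bibitem{IT} J. R. Ipser, K. S. Thorne, Relativistic, spherically symmetric star clusters I, Astrophys. J. 154 (1968).
\bibitem{LMR} M. Lemou, F. M\'ehats, P. Rapha\"el, Orbital stability of spherical galactic models, Invent. Math. 187 (2012).
\bibitem{LZ} H. Li, W. Zou, Normalized ground states for semilinear elliptic systems with critical and subcritical nonlinearities, J. Fixed Point Theory Appl. 23 (2021).
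\bibitem{RaR} T. Ramming, G. Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case: a simple proof for finite extension, SIAM J. Math. Anal. 45 (2013).
\bibitem{Rein} G. Rein, Stability and instability results for equilibria of a (relativistic) self-gravitating collisionless gas: a review, Classical Quantum Gravity 40 (2023).
\bibitem{RR} G. Rein, A. D. Rendall, Global existence of solutions of the spherically symmetric Vlasov--Einstein system with small initial data, Comm. Math. Phys. 150 (1992); erratum, 176 (1996).
\bibitem{RRS} G. Rein, A. D. Rendall, J. Schaeffer, A regularity theorem for solutions of the spherically symmetric Vlasov--Einstein system, Comm. Math. Phys. 168 (1995).
\bibitem{S} N. Soave, Normalized ground states for the NLS equation with combined nonlinearities: the Sobolev critical case, J. Funct. Anal. 279 (2020).
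\bibitem{W} G. Wolansky, Static solutions of the Vlasov--Einstein system, Arch. Ration. Mech. Anal. 156 (2001).
\bibitem{ZP} Ya. B. Zel'dovich, M. A. Podurets, The evolution of a system of gravitationally interacting point masses, Soviet Astron. 9 (1966).
\end{thebibliography}

\end{document}
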